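\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{innercustomcor}{Corollary}
\newenvironment{customcor}[1]{\renewcommand\theinnercustomcor{#1}\innercustomcor}{\endinnercustomcor}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fD}{\mathfrak D}
\newcommand{\sM}{\mathsf M}
\newcommand{\sA}{\mathsf A}
\newcommand{\vir}{\mathsf{vir}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}

\title{Logarithmic Gromov--Witten theory and the rational quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

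\begin{document}

\begin{abstract}
We study the Gromov--Witten cycles of varieties that dominate a non-uniruled variety of dimension at least three. For a suitable birational model and boundary, the logarithmic cycles of any bounded degree are tautological in cohomology, with no condition on the fibers or on the insertions. We deduce that the Gromov--Witten cycles of every smooth projective variety are generated by those of rationally connected fibrations, of no greater dimension, over points, curves, and surfaces. This is a dimension-preserving reduction of the Levine--Pandharipande conjecture. The conjecture itself remains open.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Levine and Pandharipande conjectured that the Gromov--Witten cycles of a smooth projective variety lie in the tautological cohomology of the moduli space of curves~\cite[Section~0.8]{LP}; see also~\cite{ABPZ}. The main approaches use a torus action, or a degeneration into simple pieces, and a given variety need have neither. In this article we use a structure that every variety has, its maximal rationally connected fibration. When the base has dimension at least three, the variety contributes no cycles beyond those already produced in lower dimension.

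\subsection{Tautological systems} The \emph{Gromov--Witten cycles} of $X$ are the classes
\[
\pi_\star\left(\mathsf{ev}^\star(\gamma)\cap[\Mbar_{g,n}(X,\beta)]^{\vir}\right)\in H^\star(\Mbar_{g,n}),\qquad \gamma\in H^\star(X^n).
\]
To compare targets, call a collection of subspaces of the groups $H^\star(\Mbar_{g,n})$ a \emph{tautological system} if it contains the tautological classes and is stable under
\begin{enumerate}
\item permutation of markings and multiplication by tautological classes,
\item pushforward and pullback along forgetful maps, and
\item pushforward of exterior products along gluing maps.
\end{enumerate}
Let $\mathsf S^{<d}$ be the system generated by the Gromov--Witten cycles of all smooth projective varieties of dimension less than $d$. The conjecture holds below dimension $d$ exactly when $\mathsf S^{<d}$ consists of tautological classes.

\subsection{Logarithmic cycles over a base} A \emph{pair} $(X,D)$ is a smooth connected projective variety with a simple normal crossings divisor. Discrete data $\Lambda$ consist of a genus $g$, a curve class $\beta$, and $n$ markings with nonnegative contact orders. Write $\sM_\Lambda(X|D)$ for the space of logarithmic stable maps~\cite{AC,Chen,GS}, or for any subdivision of it. A \emph{logarithmic cycle} of type $\Lambda$ is a class
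\[
\pi_\star\left(\xi\cap[\sM_\Lambda(X|D)]^{\vir}\right)\in H^\star(\Mbar_{g,n}),\qquad \xi\in H^\star(\sM_\Lambda(X|D)).
\]
The class $\xi$ is arbitrary. Thus descendants, odd insertions, and the exotic insertions of~\cite{MR25}, which come from blowups of the evaluation space, are all allowed.

\begin{customthm}{A}\label{thm:A}
Let $f\colon(X,D)\to(Z,B)$ be a logarithmically smooth morphism of pairs with $\dim Z\geq3$. Let $\Lambda$ be discrete data with $K_Z\cdot f_\star\beta\geq0$. If $g=1$ and $f_\star\beta=0$, assume also that $Z\smallsetminus B$ has Euler characteristic zero. Then every logarithmic cycle of $(X,D)$ of type $\Lambda$ is tautological.
\end{customthm}

The inequality holds for every nonempty moduli space if $K_Z$ is nef, or if $B$ contains the support of a pluricanonical divisor. Nothing is assumed about the fibers of $f$.

\subsection{Absolute cycles and the rational quotient} The \emph{rational quotient} of $X$ is the base of its maximal rationally connected fibration. It is a point if $X$ is rationally connected, and is birational to $X$ if $X$ is not uniruled.

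\begin{customthm}{B}\label{thm:B}
Let $X$ be a smooth connected projective variety of dimension $d$ whose rational quotient has dimension at least three. Then all Gromov--Witten cycles of $X$ lie in $\mathsf S^{<d}$.
\end{customthm}

No minimal model is needed, and $X$ may be rigid. Induction on the dimension gives a statement about every target.

\begin{customcor}{C}\label{cor:C}
The Gromov--Witten cycles of any smooth projective variety of dimension $d$ lie in the tautological system generated by varieties of dimension at most $d$ whose rational quotient is a point, a curve, or a surface. In particular, a counterexample of least dimension to the Levine--Pandharipande conjecture is birational to a rationally connected fibration over a base of dimension at most two.
\end{customcor}

\subsection{What remains open} We do not prove the conjecture. Corollary~\ref{cor:C} leaves surfaces and uniruled varieties with small rational quotient, including all Fano varieties. Our method uses a base whose spaces of maps have nonpositive virtual dimension in positive genus, and the rational quotient does not provide one in these cases.

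\subsection{Overview} If $K_Z$ is nef and $\dim Z\geq3$, unpointed maps of positive genus to $Z$ have virtual dimension at most zero. This observation is folklore. One would like to pull it back along $X\dashrightarrow Z$, and conclude that the virtual class of $X$ involves only finitely many domain curves. Classes supported over finitely many curves are tautological.

\subsubsection{Two obstacles} The map to the rational quotient is not smooth, so there is no virtual pullback along it. Also, the canonical class of the base is only pseudoeffective, so it can be negative on curves.

A boundary divisor removes both obstacles. Toroidalization makes the map logarithmically smooth. Logarithmic curves meet every boundary component nonnegatively, so in bounded degree it is enough to put an effective approximation to $K_Z$ in the boundary.

\subsubsection{Removing the boundary} We realize the resulting pair as one component of an isotrivial degeneration of $X$. Every other component has a nontrivial $\Gm$-action, so its cycles come from lower dimension. The degeneration theory of Maulik--Ranganathan then applies.

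\subsection{Broader context} The conjecture is known for toric varieties and homogeneous spaces~\cite{GP}, curves~\cite{FP,Janda}, and complete intersections in projective space~\cite{ABPZ}. Ranganathan and Urundolil Kumaran proved that the primary logarithmic cycles of toric pairs are tautological, and pointed to logarithmic degeneration as a route to the general case~\cite{RUK}. Their result holds in the logarithmic Chow ring, while ours is cohomological.

The closest earlier work is that of Maulik--Ranganathan~\cite{MR25}. They express the cycles of a smooth fiber through those of the strata of a special fiber, and prove the conjecture for many toric complete intersections. In an isotrivial degeneration like ours one stratum is birational to $X$, so their theorem alone does not lower the dimension. Theorem~\ref{thm:A} disposes of that stratum.

The use of isotrivial degenerations follows Maulik--Pandharipande~\cite{MP} and Hu--Li--Ruan~\cite{HLR}. Our comparison of virtual classes combines Manolache's virtual pullback~\cite{Man} with the stacks of contractions used by Behrend and Abramovich--Wise~\cite{Beh,AW}. As in~\cite{RUK}, we subdivide to make the relevant morphism flat.

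\subsection{User's guide} Section~\ref{sec:fibers} treats classes supported on fibers of forgetful maps. Section~\ref{sec:base} proves Theorem~\ref{thm:A}, and Section~\ref{sec:absolute} proves Theorem~\ref{thm:B}. We work over $\mathbb C$ with rational coefficients, and identify the homology and cohomology of $\Mbar_{g,n}$. Logarithmic structures are fine and saturated, and subdivisions are projective.

\section{Cycles on fibers of forgetful maps}\label{sec:fibers}

\subsection{Fibers are tautological} Let $\phi\colon\Mbar_{g,n}\to\Mbar_{g,m}$ forget the last $n-m$ markings, where $2g-2+m>0$. Write $F_c$ for the fiber over a stable curve $c$. It is a projective scheme.

\begin{lemma}\label{lem:fiber}
For every $c$, the image $I_c$ of $H_\star(F_c)\to H_\star(\Mbar_{g,n})$ is tautological.
\end{lemma}

\begin{proof}
Let $c_v$ be the pointed components of the normalization of $c$. Each distribution of the forgotten markings among these components gives a gluing map $\prod_vF_{c_v}\to F_c$. The sources are smooth and projective, and together they cover $F_c$. The cohomology of $\Mbar_{g,n}$ is pure, so Deligne's weight argument~\cite[Proposition~8.2.7]{Del} shows that their homology spans $I_c$. Hence $I_c$ is spanned by gluing pushforwards of $\bigotimes_vI_{c_v}$.

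This reduces the lemma to smooth curves. It also proves the lemma for a curve $c_0$ whose normalized components are all three-pointed lines. In that case each $F_{c_v}$ is a space $\Mbar_{0,k}$, whose homology is tautological~\cite{Keel}.

Over the connected stack $\mathcal M_{g,m}$ the map $\phi$ is smooth and proper, so $I_c$ is the same for all smooth $c$. Choose an analytic chart at $c_0$ small enough that its preimage has the homology of $F_{c_0}$. Taking a smooth $c$ in this chart gives $I_c\subset I_{c_0}$.
\end{proof}

From now on $m=0$ if $g\geq2$ and $m=1$ if $g=1$. A homology class on a stack over $\Mbar_{g,n}$ is \emph{vertical} if it is pushed forward from the preimage of finitely many points of $\Mbar_{g,m}$. Vertical classes stay vertical after capping with a cohomology class. By Lemma~\ref{lem:fiber}, their pushforwards to $\Mbar_{g,n}$ are tautological.

\section{Virtual classes over a base}\label{sec:base}

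Fix a logarithmically smooth morphism of pairs $f\colon(X,D)\to(Z,B)$ and set $r=\dim Z$. Fix data $\Lambda$ of genus $g\geq1$, with $2g-2+n>0$ and nonempty moduli space.

\subsection{Setup and discrete data} The components of $D$ define a smooth morphism $X\to\sA_X=[\mathbb A^1/\Gm]^k$, with relative tangent bundle $T_X^{\log}$. Define $Z\to\sA_Z$ in the same way. Pulling back the components of $B$ gives a monomial map $\sA_X\to\sA_Z$. Logarithmic smoothness of $f$ says that
\[
X\longrightarrow\mathcal Z:=Z\times_{\sA_Z}\sA_X
\]
is smooth. We therefore have an exact sequence of vector bundles
\begin{equation}\label{eq:tangent}
0\to T_{X/\mathcal Z}\to T_X^{\log}\to f^\star T_Z^{\log}\to0.
\end{equation}

Define data $\overline\Lambda$ on $(Z,B)$ as follows. The genus is $g$, the class is $\overline\beta=f_\star\beta$, and we retain exactly the markings that have nonzero contact with $B$. There is one \emph{exceptional case}, $g=1$ and $\overline\beta=0$, in which we retain the first marking instead. Let $\ell$ be the number of retained markings.

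Abbreviate the unsubdivided spaces of stable maps to $\sM(X)$ and $\sM(Z)$. Composition with $f$, followed by forgetting and stabilization, gives a map $\sM(X)\to\sM(Z)$~\cite[Appendix~B]{AMW}.

Let $\fM_X$ and $\fM_Z$ be the stacks of prestable logarithmic maps to $\sA_X$ and $\sA_Z$ with these data. They are logarithmically \'etale over $\fM_{g,n}$ and $\fM_{g,\ell}$. The maps $\sM(X)\to\fM_X$ and $\sM(Z)\to\fM_Z$ are strict, and the virtual classes are the virtual pullbacks of the fundamental classes~\cite{AW}. By a subdivision of $\sM(X)$ we mean the base change of a subdivision of $\fM_X$, with virtual class defined in the same way. The virtual dimension of $\sM(Z)$ is
\begin{equation}\label{eq:vdim}
\delta=(3-r)(g-1)-(K_Z+B)\cdot\overline\beta+\ell.
\end{equation}

\subsection{The stack of contractions} Let $\mathfrak C$ be the stack of morphisms $c\colon C\to\overline C$ from an $n$-pointed to an $\ell$-pointed prestable curve of genus $g$ that contract trees of rational curves, are isomorphisms elsewhere, and respect the retained markings. Such maps satisfy $Rc_\star\mathcal O_C=\mathcal O_{\overline C}$. After locally adding markings, they are the stabilization maps for a forgetful morphism between spaces of stable curves. Hence $\mathfrak C$ is strict and \'etale over $\fM_{g,n}$ and logarithmically smooth over $\fM_{g,\ell}$; compare~\cite{Beh,AW}.

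A logarithmic map $C\to\sA_Z$ is a tuple of sections of the characteristic monoid of $C$. Such sections descend to $\overline C$ in at most one way. If they descend on a geometric fiber, they descend nearby. Let
\[
\fD\subset\fM_X\times_{\fM_{g,n}}\mathfrak C
\]
be the open substack on which $C\to\sA_X\to\sA_Z$ descends. The map $\fD\to\fM_X$ is strict and \'etale. The map $w\colon\fD\to\fM_Z$ is logarithmically smooth, because $\fD$ is logarithmically smooth over $\fM_{g,\ell}$ and $\fM_Z$ is logarithmically \'etale over it.

We replace these stacks by finite type open substacks containing the images of the spaces of stable maps. There is then a factorization
\[
\sM(X)\xrightarrow{\ u\ }\mathsf N:=\sM(Z)\times_{\fM_Z}\fD\xrightarrow{\ v\ }\fD .
\]
To treat a subdivision of $\sM(X)$, pull this entire row back along the corresponding subdivision of $\fM_X$. The map $w$ remains logarithmically smooth. We do so without changing notation.

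\subsection{Comparing virtual structures} Write $v^!$ for the virtual pullback defined by $\sM(Z)\to\fM_Z$ and its base changes.

\begin{lemma}\label{lem:pullback}
The morphism $u$ has a perfect obstruction theory, and $[\sM(X)]^{\vir}=u^!v^![\fD]$.
\end{lemma}

\begin{proof}
Let $p\colon C\to\fD$ be the universal source curve. Consider the stack over $\fD$ of lifts of $C\to\sA_X$ to $\mathcal Z$. A lift includes a map $C\to Z$. It factors through $\overline C$ exactly when it has degree zero on the contracted trees, which is an open condition. The descended map is compatible with $\overline C\to\sA_Z$, since $c_\star\mathcal O_C=\mathcal O_{\overline C}$. Thus $\mathsf N$ is open in this stack of lifts. As $Rc_\star\mathcal O_C=\mathcal O_{\overline C}$, its obstruction theory $(Rp_\star T_Z^{\log})^\vee$ is the pullback of that of $\sM(Z)$.

Similarly, $\sM(X)$ is open in the stack over $\mathsf N$ of lifts of $C\to\mathcal Z$ to $X$. Since $X\to\mathcal Z$ is smooth, $u$ has the perfect obstruction theory $(Rp_\star T_{X/\mathcal Z})^\vee$. The sequence~\eqref{eq:tangent} makes the theories of $u$, $v$, and $vu$ a compatible triple. Functoriality~\cite[Theorem~4.8]{Man} gives $(vu)^!=u^!v^!$. Finally, $(vu)^![\fD]$ is the virtual class, because $\fD\to\fM_X$ is \'etale.
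\end{proof}

\begin{proposition}\label{prop:vertical}
If $\delta<0$, then $[\sM(X)]^{\vir}=0$. If $\delta=0$, then $[\sM(X)]^{\vir}$ is vertical.
\end{proposition}

\begin{proof}
The map $w$ is a logarithmically smooth morphism of logarithmically smooth stacks of finite type. By toroidal flattening~\cite{AK,Mol}, there are subdivisions $\fD^\dagger\to\fD$ and $\fM_Z^\dagger\to\fM_Z$ for which $w$ lifts to a flat map $w^\dagger$. Let $q\colon\mathsf N^\dagger\to\mathsf N$ and $\sM(Z)^\dagger$ be the base changes. Virtual pullback commutes with proper pushforward and flat pullback~\cite[Theorem~4.1]{Man}, so
\[
v^![\fD]=q_\star v^![\fD^\dagger]=q_\star(w^\dagger)^\star\zeta,\qquad \zeta=v^![\fM_Z^\dagger]\in\mathsf{CH}_\delta(\sM(Z)^\dagger).
\]
The stack $\sM(Z)^\dagger$ is Deligne--Mumford. If $\delta<0$ then $\zeta=0$, and Lemma~\ref{lem:pullback} gives the first claim.

If $\delta=0$, then $\zeta$ lies over a finite set $W\subset\sM(Z)$. Since $u^!$ commutes with pushforward along closed immersions, $[\sM(X)]^{\vir}$ is pushed forward from the preimage of $W$. On that preimage, $C$ is obtained from one of finitely many curves $\overline C$ by inserting rational trees. Its image in $\Mbar_g$, or its $j$-invariant when $g=1$, therefore takes finitely many values.
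\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}} In genus zero all cohomology is tautological. In positive genus it suffices to show that the virtual class is vertical.

\smallskip\noindent{\sc Step I. The general case.} Outside the exceptional case, each retained marking has positive contact with $B$. The contact orders add up to $B\cdot\overline\beta$, so $\ell\leq B\cdot\overline\beta$. By~\eqref{eq:vdim},
\[
\delta\leq(3-r)(g-1)-K_Z\cdot\overline\beta\leq0,
\]
and Proposition~\ref{prop:vertical} applies.

\smallskip\noindent{\sc Step II. The exceptional case.} Here $\sM(Z)=\Mbar_{1,1}\times Z$. It is smooth over $\fM_Z$, with obstruction bundle $\mathbb E^\vee\boxtimes T_Z^{\log}$, where $\mathbb E$ is the Hodge bundle. Lemma~\ref{lem:pullback} gives
\[
[\sM(X)]^{\vir}=\left(c_r(T_Z^{\log})-\lambda_1c_{r-1}(T_Z^{\log})\right)\cap u^![\mathsf N].
\]
The degree of $c_r(T_Z^{\log})$ is $\chi(Z\smallsetminus B)=0$, so this class vanishes in $H^{2r}(Z)$. The class $\lambda_1$ is a multiple of the point class of $\Mbar_{1,1}$, so the remaining term is vertical.\qed

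\section{From logarithmic to absolute cycles}\label{sec:absolute}

\subsection{Summarizing the work of Maulik--Ranganathan} We need the two ingredients from which~\cite[Theorem~C]{MR25} is assembled. The first is the degeneration formula, developed in~\cite{R,MR23,MR25}. The second is the reconstruction of logarithmic cycles from absolute ones~\cite{MR25}. The compactified torus bundles over strata that occur are called \emph{broken toric bundles} there.

\begin{theorem}[Maulik--Ranganathan]\label{thm:MR}
Let $\mathcal X\to\PP^1$ be a flat morphism from a smooth projective variety. Suppose it is smooth away from $0$ and that $\mathcal X_0$ is reduced with simple normal crossings.
\begin{enumerate}
\item A Gromov--Witten cycle of a smooth fiber, with class $\beta\in H_2(\mathcal X)$ and insertions from $\mathcal X$, is a linear combination of stabilized gluings of vertex terms whose curve classes add up to $\beta$. Each vertex term is a logarithmic Gromov--Witten cycle with exotic insertions. Its target is either a component of $\mathcal X_0$ relative to the double locus, or a broken toric bundle over a smaller stratum.
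\item The logarithmic Gromov--Witten cycles with exotic insertions of a pair $(Y,E)$, or of a broken toric bundle over it, lie in the tautological system generated by the ordinary Gromov--Witten cycles of $Y$ and of the closed strata of $E$.
\end{enumerate}
\end{theorem}

\subsection{Targets with a torus action} The following is a standard consequence of virtual localization.

\begin{lemma}\label{lem:torus}
Let $P$ be a smooth connected projective variety of dimension $d$ with a nontrivial $\Gm$-action. Its Gromov--Witten cycles lie in $\mathsf S^{<d}$.
\end{lemma}

\begin{proof}
Lift the insertions to equivariant cohomology and apply~\cite{GP}; the formula with nonisolated fixed points and orbits is worked out in~\cite{MM,FL}. Let $P_i$ be the fixed components. Up to a finite cover, each fixed locus of stable maps is a fiber product, over copies of the $P_i$, of spaces of stable maps to the $P_i$ and proper spaces of rational chains. Its virtual class is the diagonal pullback of the product of the virtual classes. The inverse Euler class of its virtual normal bundle expands in classes on the spaces of chains, evaluation classes, $\psi$-classes, and characteristic classes of the derived pushforwards of the weight summands of $N_{P_i/P}$.

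Insert K\"unneth decompositions of the diagonals. Stabilization contracts the chains, so they contribute numbers. We are left with gluings of twisted descendant cycles of the $P_i$. Grothendieck--Riemann--Roch on the universal curve removes the twisting~\cite{CG}, and comparison with the $\psi$-classes of $\Mbar_{g,n}$ removes the descendants~\cite{KM}. By the splitting axiom, both steps use only the operations of a tautological system. Each $P_i$ has dimension less than $d$.
\end{proof}

\subsection{Choosing the boundary} Let $X$ be as in Theorem~\ref{thm:B}. Choose a smooth projective model $\varphi\colon X\dashrightarrow Z_0$ of the rational quotient, of dimension $r\geq3$. The variety $Z_0$ is not uniruled~\cite{GHS}, so $K_{Z_0}$ is pseudoeffective~\cite{BDPP}.

Fix a very ample divisor $H$ on $Z_0$. Its strict transform under $\varphi$ gives a linear system on $X$, of class $L$ say, with base locus the indeterminacy locus of $\varphi$. Fix an ample divisor $A$ on $X$ with $A-L$ ample.

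\begin{proposition}\label{prop:boundary}
For each rational $\epsilon>0$ there are a logarithmically smooth morphism of pairs $f\colon(Y,E)\to(Z,B)$ and a birational morphism $\sigma\colon Y\to X$ such that
\begin{enumerate}
\item $\sigma$ is an open immersion on $Y\smallsetminus E$,
\item $\dim Z=r$ and $\chi(Z\smallsetminus B)=0$, and
\item $f^\star K_Z+\epsilon\,\sigma^\star A$ is $\QQ$-linearly equivalent to the sum of a nef divisor and an effective divisor supported on $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\sc Step I. Toroidalization.} The class $K_{Z_0}+\epsilon H$ is big, so it is $\QQ$-linearly equivalent to an effective divisor $N$. Let $U\subset X$ be the dense open set where $\varphi$ is defined, is smooth, and avoids the support of $N$.

Apply weak toroidalization~\cite{AK}, in the form~\cite[Theorem~1.1]{ADK}, to the closure of the graph of $\varphi$ and the complement of $U$ in it. This gives birational morphisms $\sigma\colon Y\to X$ and $\tau\colon Z\to Z_0$ and a dominant toroidal morphism of pairs $f\colon(Y,E)\to(Z,B)$ lifting $\varphi$, such that $\sigma$ embeds $Y\smallsetminus E$ in $U$. In characteristic zero such an $f$ is logarithmically smooth.

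\smallskip\noindent{\sc Step II. The Euler characteristic.} Let $W\subset Z$ be smooth and transverse to the strata of $B$. Let $Z'$ be the blowup along $W$, with the exceptional divisor added to the boundary. Then $Y\times_ZZ'$ is smooth over $Z'\times_{\sA_Z}\sA_Y$, which is smooth over $\sA_Y\times[\mathbb A^1/\Gm]$. So $Y\times_ZZ'$ is again a pair, logarithmically smooth over $Z'$, and its interior is open in $Y\smallsetminus E$.

This operation changes $\chi(Z\smallsetminus B)$ by $-\chi(W\smallsetminus B)$. Taking for $W$ a general complete intersection curve of large degree makes the Euler characteristic nonnegative. Taking a point of the interior lowers it by one. We can therefore arrange (1) and (2), with $Y\smallsetminus E$ still contained in $U$.

\smallskip\noindent{\sc Step III. Positivity.} Write $\sigma^\star L\sim f^\star\tau^\star H+F$, with $F$ effective and lying over the indeterminacy locus. Then
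\[
f^\star K_Z+\epsilon\,\sigma^\star A\sim_\QQ f^\star\tau^\star N+f^\star K_{Z/Z_0}+\epsilon F+\epsilon\,\sigma^\star(A-L).
\]
The last term is nef and the others are effective. The first and third are supported on $E$ by the choice of $U$. On $Y\smallsetminus E$ the composite $\tau f=\varphi$ is smooth, so $\tau$ is \'etale along $f(Y\smallsetminus E)$. Hence the second term is supported on $E$ too.
\end{proof}

\subsection{A degeneration with prescribed component}

\begin{proposition}\label{prop:degeneration}
Let $(Y,E)$ be a pair and $\sigma\colon Y\to X$ a birational morphism that is an open immersion on $Y\smallsetminus E$. There is a birational morphism $\mathcal X\to X\times\PP^1$ from a smooth projective variety, an isomorphism away from $0\in\PP^1$, with the following properties.
\begin{enumerate}
\item The fiber $\mathcal X_0$ is reduced with simple normal crossings.
\item One component of $\mathcal X_0$, with its double locus, is a subdivision of $(Y,E)$ over $X$.
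\item Every other component has a nontrivial $\Gm$-action.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $X$ is smooth, there is an effective $\sigma$-exceptional divisor whose negative is $\sigma$-ample. Adding $E$ to a large multiple of it gives an effective divisor $G$, with support exactly $E$, such that $-G$ is $\sigma$-ample. After replacing $G$ by a multiple, $Y$ is the blowup of the ideal $I=\sigma_\star\mathcal O_Y(-G)$, and $I\mathcal O_Y=\mathcal O_Y(-G)$.

Let $t$ be the coordinate on $\PP^1$, scaled by $\Gm$. Blow up $X\times\PP^1$ along the invariant ideal $(I,t)$. The chart attached to a local section $h$ of $I$ has coordinate ring
\[
\mathcal O_X[I/h][s],\qquad t=hs.
\]
These charts glue to the total space $V$ of a line bundle on $Y$. On $V$, the divisor of $t$ is the zero section, with multiplicity one, plus the pullback of $G$. Its support has simple normal crossings. Choose an equivariant resolution of the total space and special fiber that is an isomorphism over $V$ and away from $t=0$~\cite{BM}.

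Now apply semistable reduction~\cite{KKMS}: adjoin a root of $t$, normalize, and make a projective toroidal modification. The action of a finite cover of $\Gm$ lifts through each step, and we obtain (1). The component $Y$ has multiplicity one, so the base change does not alter the quotient of the toroidal lattice by its ray. Its transform is therefore a subdivision of $(Y,E)$, which gives (2).

Suppose a component of $\mathcal X_0$ is fixed pointwise. The coordinate on the base is a local equation for it, so its normal weight is positive. It therefore contains the limits at $0$ of a dense open set of points of $\mathcal X$. But the limit of a general point lies in $Y\smallsetminus E$. This proves (3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}} Fix an effective class $\beta$ on $X$, possibly zero. Put $a=A\cdot\beta$ and $\epsilon=1/(a+1)$. Apply Proposition~\ref{prop:boundary} and then Proposition~\ref{prop:degeneration}. Subdividing $(Y,E)$ preserves the conclusions of Proposition~\ref{prop:boundary}, so we may take $(Y,E)$ itself to be the distinguished component of $\mathcal X_0$.

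The total space $\mathcal X$ maps to $X$. Hence all insertions extend to $\mathcal X$, distinct curve classes on $X$ stay distinct in $\mathcal X$, and $A$ pulls back to a nef class. Theorem~\ref{thm:MR}(1) writes each cycle of class $\beta$ in terms of vertex terms of $A$-degree at most $a$. It suffices to place each of these in $\mathsf S^{<d}$.

\smallskip\noindent{\sc Step I. The distinguished component.} Let $\beta'$ be the class of a logarithmic map to $(Y,E)$, with $\sigma^\star A\cdot\beta'\leq a$. Its intersection with each component of $E$ is a sum of contact orders, and so is nonnegative. Proposition~\ref{prop:boundary}(3) gives
\[
K_Z\cdot f_\star\beta'\ \geq\ -\epsilon\,\sigma^\star A\cdot\beta'\ \geq\ -\frac{a}{a+1}\ >\ -1 .
\]
The left side is an integer, so it is nonnegative. Since $r\geq3$ and $\chi(Z\smallsetminus B)=0$, Theorem~\ref{thm:A} shows that these vertex terms are tautological.

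\smallskip\noindent{\sc Step II. The other vertices.} By Theorem~\ref{thm:MR}(2), the remaining terms lie in the system generated by the ordinary cycles of the closed strata of $\mathcal X_0$ other than $Y$. Such a stratum either has dimension less than $d$, or is a component with a nontrivial $\Gm$-action. Its cycles lie in $\mathsf S^{<d}$, by definition in the first case and by Lemma~\ref{lem:torus} in the second.\qed

\medskip
Corollary~\ref{cor:C} follows by induction on $d$. A variety whose rational quotient has dimension at most two is among the listed generators. For any other variety, Theorem~\ref{thm:B} lowers the dimension.

\subsection{Examples} We end with two cases in which no hypothesis on lower-dimensional targets is needed.

\subsubsection{Smooth fibrations} Let $X\to Z$ be a smooth morphism of smooth projective varieties, with $K_Z$ nef and $\dim Z\geq3$. Theorem~\ref{thm:A} applies with empty boundary, so the Gromov--Witten cycles of $X$ are tautological in every genus other than one. If $\chi(Z)=0$, the full conjecture holds for $X$. This covers every variety that is smooth over an abelian variety of dimension at least three, whatever its fibers.

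\subsubsection{Pluricanonical boundaries} Let $(X,D)$ be a pair of dimension at least three such that $D$ contains the support of a pluricanonical divisor. Taking $f$ to be the identity shows that all its logarithmic cycles in nonzero curve classes are tautological. No assumption is made on the strata of $D$, so this does not follow from Theorem~\ref{thm:MR}(2).

\begin{thebibliography}{99}

\bibitem{AC} D.~Abramovich and Q.~Chen, \emph{Stable logarithmic maps to Deligne--Faltings pairs II}, Asian J. Math. 18 (2014).

\bibitem{ADK} D.~Abramovich, J.~Denef, and K.~Karu, \emph{Weak toroidalization over non-closed fields}, Manuscripta Math. 142 (2013).

\bibitem{AK} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. 139 (2000).

\bibitem{AMW} D.~Abramovich, S.~Marcus, and J.~Wise, \emph{Comparison theorems for Gromov--Witten invariants of smooth pairs and of degenerations}, Ann. Inst. Fourier 64 (2014).

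\bibitem{AW} D.~Abramovich and J.~Wise, \emph{Birational invariance in logarithmic Gromov--Witten theory}, Compos. Math. 154 (2018).

\bibitem{ABPZ} H.~Arg\"uz, P.~Bousseau, R.~Pandharipande, and D.~Zvonkine, \emph{Gromov--Witten theory of complete intersections via nodal invariants}, arXiv:2109.13323.

\bibitem{Beh} K.~Behrend, \emph{The product formula for Gromov--Witten invariants}, J. Algebraic Geom. 8 (1999).

\bibitem{BM} E.~Bierstone and P.~Milman, \emph{Resolution except for minimal singularities I}, Adv. Math. 231 (2012).

\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun, and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem{Chen} Q.~Chen, \emph{Stable logarithmic maps to Deligne--Faltings pairs I}, Ann. of Math. 180 (2014).

\bibitem{CG} T.~Coates and A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).

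\bibitem{Del} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem{FP} C.~Faber and R.~Pandharipande, \emph{Relative maps and tautological classes}, J. Eur. Math. Soc. 7 (2005).

\bibitem{FL} H.~Fan and Y.-P.~Lee, \emph{Towards a quantum Lefschetz hyperplane theorem in all genera}, Geom. Topol. 23 (2019).

\bibitem{GHS} T.~Graber, J.~Harris, and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem{GS} M.~Gross and B.~Siebert, \emph{Logarithmic Gromov--Witten invariants}, J. Amer. Math. Soc. 26 (2013).

\bibitem{HLR} J.~Hu, T.-J.~Li, and Y.~Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008).

\bibitem{Janda} F.~Janda, \emph{Gromov--Witten theory of target curves and the tautological ring}, Michigan Math. J. 66 (2017).

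\bibitem{Keel} S.~Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992).

\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford, and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem{KM} M.~Kontsevich and Yu.~Manin, \emph{Relations between the correlators of the topological sigma-model coupled to gravity}, Comm. Math. Phys. 196 (1998).

\bibitem{LP} M.~Levine and R.~Pandharipande, \emph{Algebraic cobordism revisited}, Invent. Math. 176 (2009).

\bibitem{Man} C.~Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).

\bibitem{MP} D.~Maulik and R.~Pandharipande, \emph{A topological view of Gromov--Witten theory}, Topology 45 (2006).

\bibitem{MR23} D.~Maulik and D.~Ranganathan, \emph{Logarithmic enumerative geometry for curves and sheaves}, arXiv:2311.14150.

\bibitem{MR25} D.~Maulik and D.~Ranganathan, \emph{Gromov--Witten theory, degenerations, and the tautological ring}, arXiv:2510.04779.

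\bibitem{Mol} S.~Molcho, \emph{Universal stacky semistable reduction}, Israel J. Math. 242 (2021).

\bibitem{MM} A.~Musta\c t\u a and A.~Musta\c t\u a, \emph{Gromov--Witten invariants for varieties with $\mathbb C^*$ action}, arXiv:1505.01471.

\bibitem{R} D.~Ranganathan, \emph{Logarithmic Gromov--Witten theory with expansions}, Algebr. Geom. 9 (2022).

\bibitem{RUK} D.~Ranganathan and A.~Urundolil Kumaran, \emph{Logarithmic Gromov--Witten theory and double ramification cycles}, arXiv preprint (2022).

\end{thebibliography}

\end{document}
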